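\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\artanh}{\operatorname{artanh}}

\begin{document}
\title{Optimal Prioritized Distortion and Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a prioritized embedding the points of a metric space are ranked $x_1,\dots,x_n$, and the guarantees for $x_j$ depend on $j$ rather than on $n$. Elkin, Filtser and Neiman embedded every metric into $\ell_p$ so that pairs containing $x_j$ have distortion $O(\log^{4+\eps}j)$, and the image of $x_j$ is supported on the first $O(\log^4 j)$ coordinates. We reduce both bounds to $O(\log j)$, which is optimal for every fixed $p<\infty$. Our embedding is non-contractive. For $2\le p<\infty$ we also characterize the prioritized distortions that non-expansive embeddings can achieve.

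For Euclidean metrics we prove a prioritized Johnson--Lindenstrauss lemma: the best prioritized dimension for distortion $1+\eps$ is $\min\{j,\,2^{\Theta(1/\sqrt\eps)}\log j\}$, up to a constant factor. The main tool is that a map of distortion $1+\eta$ on a subset of Euclidean space extends to the whole space, using extra coordinates, with the optimal distortion $1+O(1/\log^2(1/\eta))$. These two results settle two open problems stated by Mahabadi, Makarychev, Makarychev and Razenshteyn.
\end{abstract}

\section{Introduction}

Bourgain's theorem \cite{Bou85}, as refined by Abraham, Bartal and Neiman \cite{ABN11}, embeds every $n$-point metric into $\ell_p$ with distortion and dimension $O(\log n)$. If the metric is Euclidean, the Johnson--Lindenstrauss lemma \cite{JL84} gives distortion $1+\eps$ in dimension $O(\eps^{-2}\log n)$. These bounds treat all points alike. Elkin, Filtser and Neiman \cite{EFN18} proposed to rank the points in advance, and to bound the distortion and the number of coordinates of the $j$-th point in terms of $j$ alone. Their embedding into $\ell_p$ has prioritized distortion $O(\log^{4+\eps}j)$ and prioritized dimension $O(\log^4j)$ \cite[Theorem 15]{EFN18}.

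Later work improved one of the two parameters at the expense of the other. Bartal, Filtser and Neiman \cite{BFN19} reached distortion $O(\log j)$, but every point may use $\Theta(\log n)$ coordinates. For $\ell_\infty$, Elkin and Neiman \cite{EN22} obtained distortion $O(k\log\log j)$ with dimension $O(kj^{1/k}\log n)$. Also for $\ell_\infty$, Filtser, Gottlieb and Krauthgamer \cite{FGK24} obtained distortion $O(\log j)$ with dimension $O(j)$, and distortion $O(\log\log j)$ with dimension $j^2$.

We show that no such compromise is needed. Every metric embeds into $\ell_p$, for every $p\in[1,\infty]$, with {\em prioritized distortion $O(\log j)$ and prioritized dimension $O(\log j)$} (Theorem~\ref{thm:main}). For fixed $p<\infty$ neither bound can be improved, even at $j=n$: expanders require distortion $\Omega(\log n)$ \cite{LLR95,Mat97}, and at distortion $O(\log n)$ they require dimension $\Omega(\log n)$ \cite{ABN11}. With $2^{O(p)}\log j$ coordinates the distortion drops to $O(1+(\log j)/p)$. In $\ell_\infty$ we obtain distortion $O(k)$ for all pairs, with prioritized dimension $O(j^{1/k}\log j)$ (Theorem~\ref{thm:infty}). This achieves, up to a constant factor in the distortion, the tradeoff suggested in \cite{EN22}. We do not obtain the exact distortion $2k-1$ suggested there; for $k=1$ it is ruled out by \cite{FGK24}.

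The definition in \cite{EFN18} allows a prioritized embedding to be either non-contractive or non-expansive. Theorem~\ref{thm:main}, like the embedding of \cite{BFN19}, is of the first kind, while the $\ell_p$ embeddings of \cite{EFN18} are of the second. The two notions turn out to differ. We give a non-expansive embedding with distortion $O(\log j\cdot(\log\log j)^{(1+\eps)/p})$ and dimension $O(\log j)$. For $2\le p<\infty$ we show that $\eps$ cannot be removed, whatever the dimension. In fact, for these $p$ a distortion function is achievable if and only if a certain series converges (Theorems~\ref{thm:ne-up} and~\ref{thm:ne-low}). For $p<2$ we prove only that convergence is sufficient.

Finally we consider Euclidean metrics. Elkin, Filtser and Neiman asked whether distortion $1+\eps$ is possible with prioritized dimension ${\rm polylog}\,j$; see \cite[Open Problem 2]{MMMR18}. Mahabadi et al.\ \cite{MMMR18} obtained dimension $O(\log^{3+\eps}j)$ with distortion $O(\log\log j)$ on the first $j$ points. We achieve {\em distortion $1+\eps$ with prioritized dimension $2^{O(1/\sqrt\eps)}\log j$} (Theorem~\ref{thm:jl}). In contrast to the classical lemma, the exponential dependence on $1/\sqrt\eps$ is necessary (Theorem~\ref{thm:jl-low}).

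This result rests on an extension theorem. Mahabadi et al.\ asked whether a map of distortion $1+\eta$ between subsets of Euclidean spaces extends to the whole space, using extra coordinates, with distortion that tends to $1$ as $\eta\to0$ \cite[Open Problem 1]{MMMR18}. They proved a lower bound of $1+\Omega(1/\log^2(1/\eta))$, and matched it for maps from the line to the line. We match it in all dimensions (Theorem~\ref{thm:ext}).

\subsection{Overview of Techniques}

\paragraph{General metrics.}
As in \cite{EFN18}, the points are grouped into levels by rank. Each level receives a block of coordinates, which must vanish on points of much higher priority. In \cite{EFN18} this is arranged by inserting those points into Bourgain's random sets, and each level multiplies the distortion by a logarithmic factor. We instead take the coordinates of a good embedding and wind each of them around circles whose radius is set by a {\em cutoff function}. This costs only a constant factor at distances below the cutoff. A map of Hilbert space with a similar collapsing effect appears in \cite{BMMM21}, and is used to combine terminal embeddings in \cite{CMMV26}; we need a version for $\ell_p$ with few coordinates. We then choose the cutoffs so that, at each point and each scale, one level is fully active and at most three contribute. Thus nothing is lost in summing over the levels.

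\paragraph{Non-expansive embeddings.}
The lower bound follows the uniform convexity argument for diamond graphs \cite{NR03,LN04}. We replace the diamonds by layered expanders of rapidly growing size.

\paragraph{Euclidean metrics.}
As in \cite{MMMR18}, we start from Kirszbraun extensions of the given map $f$ and of its inverse. We use them to attach an analytic curve to each point of the space, so that the curve of a point $a$ in the domain of $f$ rotates $a$ into $f(a)$. The Poisson formula then shows that distances between curves change slowly. This is in the spirit of the extension of holomorphic motions \cite{Slo91}, though no result of that theory is used. Alternating extensions with random projections, level after level, is the scheme of \cite{MMMR18}, and it accumulates an error at every level. We instead refine all the levels in parallel, by repeated halving, and the errors form a geometric series.

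\subsection{Organization}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:main} treats general metrics, Section~\ref{sec:ne} non-expansive embeddings, and Section~\ref{sec:jl} Euclidean metrics.

\section{Preliminaries}\label{sec:prelim}

Let $(X,d)$ be a finite metric space with a priority ranking $x_1,\dots,x_n$, and let $B(x,r)$ denote the closed ball. Logarithms are to base $2$, and inside asymptotic bounds $\log j$ and $\log\log j$ are taken to be at least $1$. Implied constants are absolute unless stated otherwise.

The {\em distortion} of $F:X\to\ell_p$ is the ratio between the largest and smallest values of $\|F(x)-F(y)\|_p/d(x,y)$. Let $\alpha,\beta$ be non-decreasing functions. We say that $F$ is {\em non-contractive with prioritized distortion $\alpha$} if for all $j<i$,
\[
d(x_j,x_i)\le\|F(x_j)-F(x_i)\|_p\le\alpha(j)\cdot d(x_j,x_i)~.
\]
It is {\em non-expansive with prioritized distortion $\alpha$} if for all $j<i$,
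\[
d(x_j,x_i)/\alpha(j)\le\|F(x_j)-F(x_i)\|_p\le d(x_j,x_i)~.
\]
It has {\em prioritized dimension} $\beta$ if each $F(x_j)$ vanishes outside the first $\beta(j)$ coordinates.

We use the following known results.
\begin{itemize}
\item \cite{Kir34} A Lipschitz map from a subset of $\R^d$ to $\R^m$ extends to $\R^d$ with the same Lipschitz constant (in the Euclidean norms).
\item \cite{JL84} For $0<\eta\le1/2$ and finite $A\subset\R^d$, some linear map into $\R^{O(\eta^{-2}\log|A|)}$ has distortion at most $1+\eta$ on $A$.
\item \cite{Cla36} For $2\le p<\infty$ and $x,y\in\ell_p$, we have $\|\frac{x+y}2\|_p^p+\|\frac{x-y}2\|_p^p\le\frac12(\|x\|_p^p+\|y\|_p^p)$.
\item \cite{Mat97} For every large even $N$ there is a $3$-regular expander $H$ on $N$ vertices such that, for $1\le p<\infty$ and every $f:V(H)\to\ell_p$,
\begin{equation}\label{eq:poincare}
\E_{u,v\in V(H)}\|f(u)-f(v)\|_p^p\le C_p\cdot\E_{uv\in E(H)}\|f(u)-f(v)\|_p^p~,
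\end{equation}
where $C_p$ depends only on $p$.
\end{itemize}

\section{Embedding with Prioritized Distortion and Dimension}\label{sec:main}

In this section we prove our main result. Its case $t=1$ gives distortion and dimension $O(\log j)$ in every $\ell_p$.

\begin{theorem}\label{thm:main}
Let $p\in[1,\infty]$, and let $t$ be a real number with $1\le t\le p$. Every finite metric space, with any priority ranking, has a non-contractive embedding into $\ell_p$ with prioritized distortion $O(1+(\log j)/t)$ and prioritized dimension $O(2^t(t+\log j))$.
\end{theorem}

\paragraph{Proof overview.}
The first lemma builds one block of coordinates from a set $K$ and an arbitrary cutoff $w$. The block has norm $O(w)$, and it separates $x$ from $y$ if, on the scale of $d(x,y)$, the point $x$ is close to $K$ and $w(x)$ is large. The second lemma supplies the cutoffs. Its second property controls both the dimension and the expansion caused by later blocks, and its third property ensures that every pair is separated.

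\begin{lemma}\label{lem:block}
There is an absolute constant $0<c<1/100$ with the following property. Let $1\le t\le p$, let $\mu$ be a probability measure with support $K\subseteq X$, and let $L:K\to[1,a]$ satisfy $L(z)\ge1+t^{-1}\log(1/\mu(z))$. Put $h(x)=\min_{z\in K}L(z)d(x,z)$. Then for every $w:X\to[0,\infty)$ there is a map $g:X\to\ell_p^m$, with $m=O(2^t\log(2a|K|))$, such that for all $x,y\in X$:
\begin{enumerate}
\item $\|g(x)\|_p=O(w(x))$.
\item $\|g(x)-g(y)\|_p=O(a\cdot d(x,y)+|w(x)-w(y)|)$.
\item If $h(x)\le c\cdot d(x,y)$ and $w(x)\ge d(x,y)$, then $\|g(x)-g(y)\|_p\ge c\cdot d(x,y)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cutoff}
Let $\emptyset\ne K_0\subseteq\dots\subseteq K_I=X$. There are functions $v_0,\dots,v_I:X\to[0,\infty)$ such that:
\begin{enumerate}
\item $v_l$ is $2^{l+1}$-Lipschitz.
\item $\sum_{l\ge i+2}v_l(x)\le6\cdot2^i d(x,K_i)$ for all $i$ and all $x\in X$.
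\item For $x\in K_i$ and $0<\rho\le\diam X$, some $l\le i$ has $v_l(x)\ge\rho/4$ and $\min_{i'\le l}2^{i'}d(x,K_{i'})\le\rho$.
\end{enumerate}
\end{lemma}

The lemmas are proved in Sections~\ref{sec:block} and~\ref{sec:cutoff}. We first derive the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K_l=\{x_j:\log j\le t2^l\}$. The {\em level} of a point is the least $l$ for which it lies in $K_l$, and $I$ is the level of $x_n$. Take the functions $v_l$ of Lemma~\ref{lem:cutoff}.

For $0\le l\le I$, let $g_l$ be given by Lemma~\ref{lem:block} with $K=K_l$, $w=16v_l/c$, $a=2^{l+2}$, with $\mu(x_j)$ proportional to $j^{-2}$, and with $L(z)=2^{i+2}$ for $z$ of level $i$. This choice of $L$ is allowed, because $\mu(x_j)\ge1/(2j^2)$, and $1+(1+2\log j)/t\le2^{i+2}$ when $x_j\in K_i$. Here $h(x)=4\min_{i\le l}2^id(x,K_i)$. The blocks have the following properties.
\begin{itemize}
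\item[(a)] $g_l$ is $O(2^l)$-Lipschitz and has $O(2^t\cdot t2^l)$ coordinates.
\item[(b)] $\sum_{l\ge i+2}\|g_l(x)\|_p=O(2^id(x,K_i))$ for all $x\in X$.
\item[(c)] For $x\in K_i$ and $y\in X$, some $l\le i$ has $\|g_l(x)-g_l(y)\|_p\ge c\cdot d(x,y)$.
\end{itemize}
Indeed, (a) and (b) follow from the first two items of both lemmas. For (c), the third item of Lemma~\ref{lem:cutoff} with $\rho=c\cdot d(x,y)/4$ gives a block to which the third item of Lemma~\ref{lem:block} applies.

Define $F=c^{-1}\bigoplus_{l=0}^Ig_l$. By (c), it is non-contractive. Let $x_j$ have level $i$, so that $2^i\le1+2(\log j)/t$. By (b), $g_l(x_j)=0$ for all $l\ge i+2$. Hence $F(x_j)$ is supported on the first $O(2^t\cdot t2^i)=O(2^t(t+\log j))$ coordinates. Moreover, for every $y\in X$,
\begin{align*}
c\|F(x_j)-F(y)\|_p&\le\sum_{l\le i+1}\|g_l(x_j)-g_l(y)\|_p+\sum_{l\ge i+2}\|g_l(y)\|_p\\
&\le O(2^i)\cdot d(x_j,y)+O(2^i)\cdot d(y,K_i)=O(2^i)\cdot d(x_j,y)~.\qedhere
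\end{align*}
\end{proof}

\subsection{Constant Distortion in $\ell_\infty$}

In $\ell_\infty$ the expansions of different blocks do not add up, so simpler cutoffs suffice. The exponent of $j$ in the next theorem is optimal up to a constant factor \cite{Mat96}.

\begin{theorem}\label{thm:infty}
For every $k\ge1$, every finite metric space, with any priority ranking, embeds into $\ell_\infty$ with distortion $O(k)$ and prioritized dimension $O(j^{1/k}\log j)$.
\end{theorem}
\begin{proof}
Let $K_l=\{x_j:\log j\le2^l\}$, $t_l=\max\{1,2^{l-1}/k\}$, $a_l=1+2^l/t_l\le3k$ and $h_l(x)=a_ld(x,K_l)$. Let $g_l$ be given by Lemma~\ref{lem:block} with $t=t_l$, the uniform measure on $K_l$, $L\equiv a_l$ and $w=h_{l-1}/c$. For $l=0$ take $w\equiv\diam X$. The map $\bigoplus_lg_l$ is $O(k)$-Lipschitz. Given $x\ne y$, let $l$ be minimal with $h_l(x)\le c\cdot d(x,y)$. Then block $l$ has $w(x)\ge d(x,y)$, so it separates the pair by $c\cdot d(x,y)$.

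If $x_j$ has level $i$, then $g_l(x_j)=0$ for $l>i$. For $l\le i$ we have $2^{t_l}\le2j^{1/k}$. So $x_j$ uses at most $\sum_{l\le i}O(2^{t_l}2^l)=O(j^{1/k}\log j)$ coordinates.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:block}}\label{sec:block}

We need a random embedding into the line. The next lemma is a single-coordinate form of the embedding of \cite{ABN11}, with points weighted as in \cite{BFN19}. We include a proof, which uses the partitions of \cite{CKR04} and the padding estimate of \cite{MN07}.

\begin{lemma}\label{lem:line}
Let $t\ge1$, let $c_0=2^{-10}$, and let $\mu$ be a probability measure of full support on a finite metric space $K$. There is a random function $G:K\to\R$ such that for all $x,y\in K$,
\[
|G(x)-G(y)|\le\Big(1+\frac1t\log\frac1{\mu(x)}\Big)d(x,y)\qquad\text{and}\qquad\Pr\big[|G(x)-G(y)|\ge c_0d(x,y)\big]\ge2^{-t-2}~.
\]
\end{lemma}
\begin{proof}
Let $\phi_x(R)=\log\mu(B(x,R))$. Choose $u\in[0,1)$ uniformly, and set $\Lambda_x(R)=\lfloor u+\phi_x(R)/t\rfloor$. Let $\Delta$ range over the powers of $2$ between one eighth of the minimal distance and the diameter. Independently for each $\Delta$, choose $R\in[\Delta,2\Delta]$ uniformly, and an infinite sequence of independent centers from $\mu$. Each point joins the cluster of the first center within distance $R$ of it, so clusters have diameter at most $4\Delta$. Each cluster gets an independent uniform bit. Denote the cluster of $x$ by $P(x)$ and its bit by $\sigma(x)$.

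Put $\lambda(x)=\Lambda_x(9\Delta)-\Lambda_x(\Delta/2)$, and call $x$ {\em padded} if $\lambda(x)\ge1$ and $B(x,\Delta/(8\lambda(x)))\subseteq P(x)$. Define
\[
f_\Delta(y)=\max\Big(\{0\}\cup\{\Delta-8\lambda(z)d(z,y):z\text{ is padded and }\sigma(z)=1\}\Big)~,\qquad G=\frac1{64}\sum_\Delta f_\Delta~.
\]
Only points $z\in P(y)$ give positive terms. So $f_\Delta(y)\in[0,\Delta]$ depends on the bits only through $\sigma(y)$, and it equals $\sigma(y)\Delta$ if $y$ is padded.

Fix $x\ne y$ and let $r=d(x,y)$. The scales $\Delta<8r$ contribute at most $16r$ to $\sum_\Delta|f_\Delta(x)-f_\Delta(y)|$. Let $\Delta\ge8r$, and suppose that the larger of $f_\Delta(x),f_\Delta(y)$ is positive and attained by $z$. Then $d(x,z)\le\Delta/4$, and
\[
|f_\Delta(x)-f_\Delta(y)|\le8\lambda(z)r\le8\big(\Lambda_x(16\Delta)-\Lambda_x(\Delta/4)\big)r~.
\]
These bounds telescope, and their sum is at most $48(1+t^{-1}\log(1/\mu(x)))r$. This proves the first assertion.

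For the second, take $\Delta$ with $4\Delta<r\le8\Delta$, so that $P(x)\ne P(y)$. The balls of radius $\Delta/2$ around $x$ and $y$ are disjoint. We may assume that the one around $x$ has the smaller measure, and then $\gamma:=\phi_x(9\Delta)-\phi_x(\Delta/2)\ge1$. Thus $\lambda(x)\ge1$ with probability at least $1/t$. Fix such a value of $u$, and note that $\gamma\le(\lambda(x)+1)t\le2\lambda(x)t$.

Let $\rho=\Delta/(8\lambda(x))$. The point $x$ is padded if the first center in $B(x,R+\rho)$ lies in $B(x,R-\rho)$. By Jensen's inequality, this has probability
\[
\E_R\,2^{\phi_x(R-\rho)-\phi_x(R+\rho)}\ge2^{-\E_R[\phi_x(R+\rho)-\phi_x(R-\rho)]}\ge2^{-2\rho\gamma/\Delta}\ge2^{-t/2}~.
\]
When $x$ is padded, flipping the bit of $P(x)$ changes $G(x)-G(y)$ by $\Delta/64$. So one of the two values of this bit gives $|G(x)-G(y)|\ge\Delta/128\ge c_0r$. Altogether the probability is at least $2^{-t/2}/(2t)\ge2^{-t-2}$.
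\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Let $G$ be the function of Lemma~\ref{lem:line} on $K$, so that $|G(z)-G(z')|\le\min\{L(z),L(z')\}d(z,z')$. Extend it to $X$ by $G(x)=\min_{z\in K}(G(z)+L(z)d(x,z))$. The extension is $a$-Lipschitz, and
\begin{equation}\label{eq:ext}
|G(x)-G(z)|\le L(z)d(x,z)\qquad\text{for all }x\in X,\ z\in K~.
\end{equation}
The upper bound on $G(x)$ in \eqref{eq:ext} is immediate. The lower bound holds since for each $z'\in K$ we have $G(z')\ge G(z)-L(z)d(z,x)-L(z')d(x,z')$.

\paragraph{Sampling.}
Let $\omega\in[1/2,1]$ be uniform and independent of $G$, and let $c_1=c_0/400$. Consider distinct $z,z'\in K$ at distance $\delta$, and an integer $s$ with $2^s\ge\delta/4$. Call $(G,\omega)$ {\em good} for $(z,z',s)$ if
\[
2^s|\sin(\omega\tau)|\ge c_1\delta~,\qquad\text{where }\tau=|G(z)-G(z')|/2^{s+1}~.
\]
Suppose that $|G(z)-G(z')|\ge c_0\delta$. If $\tau\le1$, then $\sin(\omega\tau)\ge\tau/4$, and every $\omega$ is good. If $\tau>1$, then $\omega\tau$ is uniform on an interval of length at least $1/2$, so $|\sin(\omega\tau)|\ge1/100$ with probability at least $1/2$. Hence $(G,\omega)$ is good with probability at least $2^{-t-3}$.

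All $s$ with $2^s\ge a\delta$ have $\tau\le1$, so they are covered by the single event $|G(z)-G(z')|\ge c_0\delta$. There are thus only $O(|K|^2\log(2a))$ events to consider. By Chernoff and union bounds, we can fix $N=O(2^t\log(2a|K|))$ samples $(G_q,\omega_q)$ such that at least $2^{-t-4}N$ of them are good for each $(z,z',s)$.

\paragraph{Construction.}
For $s\in\mathbb Z$, let $\psi_s$ be the tent function that vanishes outside $(2^{s-1},2^{s+1})$, has $\psi_s(2^s)=2^s$, and is linear on either side of $2^s$. Then $\sum_s\psi_s(w)=w$ for all $w\ge0$, and at most one term of each parity is nonzero. For $b\in\{0,1\}$ define
\[
\Phi_b(u,w)=\sum_{s\equiv b\ ({\rm mod}\ 2)}\psi_s(w)\,e^{\ii u/2^s}~.
\]
This function is $1$-Lipschitz in $u$ and $2$-Lipschitz in $w$, and $|\Phi_b(u,w)|\le w$. Viewing a complex number as two real coordinates, let
\[
g(x)=w(x)\oplus\min\{w(x),h(x)\}\oplus N^{-1/p}\bigoplus_{q=1}^N\bigoplus_{b=0}^1\Phi_b(\omega_qG_q(x),w(x))~.
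\]
The first two items of the lemma follow, since $h$ and all $G_q$ are $a$-Lipschitz.

\paragraph{Separation.}
Let $c=c_1/512$ and $r=d(x,y)>0$, and assume that $h(x)\le cr$ and $w(x)\ge r$. If $|w(x)-w(y)|\ge cr$, the first coordinate suffices. Otherwise $w(y)\ge2cr$, and if $h(y)\ge2cr$ then the second coordinate suffices. In the remaining case there are $z,z'\in K$ with $L(z)d(x,z)\le cr$ and $L(z')d(y,z')\le2cr$. Their distance $\delta$ lies in $[r/2,2r]$.

Choose $s$ with $\psi_s(w(x))\ge w(x)/2$, and let $b$ be its parity. Then $2^s\ge w(x)/2\ge\delta/4$ and $\psi_s(w(x))\ge2^{s-2}$. For each $q$ that is good for $(z,z',s)$,
\[
|\Phi_b(\omega_qG_q(z),w(x))-\Phi_b(\omega_qG_q(z'),w(x))|\ge2^{s-1}|\sin(\omega_q\tau)|\ge c_1r/4~.
\]
Replace $z$ by $x$ and $z'$ by $y$, and replace $w(x)$ by $w(y)$ in the second term. By \eqref{eq:ext}, the left side changes by at most $5cr\le c_1r/8$. So the real or the imaginary parts differ by at least $c_1r/16$. As $p\ge t\ge1$, we conclude that
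\[
\|g(x)-g(y)\|_p\ge2^{-(t+4)/p}\cdot c_1r/16\ge cr~.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cutoff}}\label{sec:cutoff}

\begin{proof}
Let $\theta$ range over all powers of $2$, including the negative ones, that are at most $\diam X$. For each $\theta$ grow a chain of sets by
\[
U_{-1}=\emptyset~,\qquad U_l=\{x\in X:d(x,U_{l-1}\cup K_l)\le\theta/2^l\}~.
\]
The rings $V_l=U_l\setminus U_{l-1}$, for $0\le l\le I$, partition $X$. Define
\[
\chi_{l,\theta}(x)=\max\{0,\ \theta-2^{l+1}d(x,V_l)\}~,\qquad v_l=\sup_\theta\chi_{l,\theta}~,
\]
with $\chi_{l,\theta}=0$ if $V_l$ is empty. The first item is clear.

Suppose that $\chi_{l,\theta}(x)>0$, so some $y\in V_l$ has $d(x,y)<\theta/2^{l+1}$. Then $x\in U_{l+1}$ if $l<I$. Also $x\notin U_{l-2}$, since otherwise $y\in U_{l-1}$. Hence $x\in V_{l-1}\cup V_l\cup V_{l+1}$, and for given $x$ and $\theta$ at most three values of $l$ have $\chi_{l,\theta}(x)>0$. If one of them is at least $i+2$, then $x\notin U_i$, which implies $\theta<2^id(x,K_i)$. Summing $3\theta$ over these values of $\theta$ gives the second item.

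For the third item, take $\theta\in(\rho/4,\rho/2]$ and the index $l$ with $x\in V_l$. As $x\in K_i\subseteq U_i$, we have $l\le i$. Also $v_l(x)\ge\theta$. Unwinding the definition of $U_l$ gives some $i'\le l$ with $d(x,K_{i'})\le\theta(2^{-i'}+\dots+2^{-l})\le\rho/2^{i'}$.
\end{proof}

\section{Non-Expansive Embeddings}\label{sec:ne}

For a non-decreasing $\alpha:\N\to[1,\infty)$ and $1\le p<\infty$, let
\[
S_p(\alpha)=\sum_{l\ge0}\bigg(\frac{2^l}{\alpha(2^{2^l})}\bigg)^p~.
\]
For $\alpha(j)=\log j\cdot(\log\log j)^\gamma$, this series converges exactly when $\gamma>1/p$. We show that for $p\ge2$ its convergence characterizes the achievable distortions, in analogy with the criterion for single trees in \cite{EFN18}.

\subsection{Upper Bound}

\begin{theorem}\label{thm:ne-up}
If $S_p(\alpha)<\infty$, then every finite metric space, with any priority ranking, has a non-expansive embedding into $\ell_p$ with prioritized distortion $O_{\alpha,p}(\alpha(j))$ and prioritized dimension $O(\log j)$. The same holds for $p=\infty$ and $\alpha(j)=\max\{1,\log j\}$.
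\end{theorem}
\begin{proof}
Take the blocks $g_l$ from the proof of Theorem~\ref{thm:main}, with $t=1$. Let $\alpha_0=\alpha(1)$ and $\alpha_l=\alpha(2^{2^{l-1}})$ for $l\ge1$. The sequence $(2^l/\alpha_l)$ has finite $\ell_p$ norm. So by (a), the map $\kappa\bigoplus_lg_l/\alpha_l$ is non-expansive for some $\kappa>0$ that depends only on $\alpha$ and $p$. If $x_j$ has level $i$, then $\alpha_l\le\alpha(j)$ for all $l\le i$. By (c), pairs containing $x_j$ are contracted by at most $\alpha(j)/(c\kappa)$. The dimension is the same as before.
\end{proof}

\subsection{Lower Bound}

\begin{theorem}\label{thm:ne-low}
If $2\le p<\infty$ and $S_p(\alpha)=\infty$, then some finite metric space and priority ranking admit no non-expansive embedding into $\ell_p$ with prioritized distortion $\alpha$.
\end{theorem}

Multiplying $\alpha$ by a constant does not affect divergence, so distortion $O(\alpha)$ is excluded as well.

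\begin{proof}
Let $M$ be a large power of $2$, and let $H$ be an expander on $2^M$ vertices that satisfies \eqref{eq:poincare}. The graph $\Gamma_M$ has layers $0,\dots,M$. Layer $0$ is a single source, layer $M$ is a single sink, and the other layers are copies of $V(H)$. The source and the sink are joined to all vertices of the adjacent layer. For $1\le i\le M-2$, we join $(u,i)$ to $(v,i+1)$ if $u=v$ or $uv\in E(H)$. All edges have length $1/M$ and are oriented toward the sink; the orientation is ignored for distances. There are at most $2^{2M}$ edges. A {\em random edge} is a uniform edge between layers $i$ and $i+1$, for a uniform $i\in\{0,\dots,M-1\}$.

Let $F:V(\Gamma_M)\to\ell_p$, and put $Y_e=M(F({\rm head}(e))-F({\rm tail}(e)))$. Each endpoint of a random edge is uniform in its layer, so $\E Y=F({\rm sink})-F({\rm source})$. Write $Z_e=Y_e-\E Y$. Apply Clarkson's inequality to $Y$ and $\E Y$, take expectations, and use $\E\|(Y+\E Y)/2\|_p^p\ge\|\E Y\|_p^p$. This gives
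\begin{equation}\label{eq:convex}
\E\|Y\|_p^p\ge\|\E Y\|_p^p+2^{1-p}\,\E\|Z\|_p^p~.
\end{equation}

Fix $M/4\le i\le3M/4$. A path from $(u,i)$ to $(v,i)$ either visits the source or the sink, or projects to a walk in $H$. So its length is at least $\min\{1/2,d_H(u,v)/M\}$. This is $1/2$ for at least half of the pairs $u,v$, because $H$ is $3$-regular. Suppose that $F$ maps these pairs to distance at least $1/(2A)$. By \eqref{eq:poincare},
\[
\E_{uv\in E(H)}\|F(u,i)-F(v,i)\|_p^p=\Omega_p(A^{-p})~.
\]
For $uv\in E(H)$ we have $M(F(u,i)-F(v,i))=Z_e-Z_{e'}$, where $e$ and $e'$ are the edges from $(v,i)$ and $(u,i)$ to $(v,i+1)$. So the average of $\|Z\|_p^p$ between layers $i$ and $i+1$ is $\Omega_p((M/A)^p)$. These values of $i$ have probability at least $1/2$, and \eqref{eq:convex} yields
\begin{equation}\label{eq:gain}
\E\|Y\|_p^p\ge\|F({\rm sink})-F({\rm source})\|_p^p+\Omega_p((M/A)^p)~.
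\end{equation}

Let $l_0$ be a large constant, and let $G_{l_0-1}$ be a single oriented edge. Obtain $G_l$ from $G_{l-1}$ by replacing every edge with a copy of $\Gamma_{2^l}$, scaled to the length of that edge. This preserves the distances between existing vertices. A copy meets the rest of the graph only at its source and sink, so the lower bound on path lengths above remains valid. The graph $G_l$ has at most $2^{2^{l+2}}$ vertices. Rank the vertices of $G_I$ in order of creation, and suppose that $F$ is a non-expansive embedding of $G_I$ with prioritized distortion $\alpha$.

Choose a random edge of $G_l$ by choosing one of $G_{l-1}$, and then a random edge of the copy that replaces it. Let $E_l\le1$ be the expected $p$-th power of the ratio between the length of its image and its own length. Applying \eqref{eq:gain} to every copy, with $A=\alpha(2^{2^{l+2}})$, gives
\[
E_l\ge E_{l-1}+\Omega_p\big((2^l/\alpha(2^{2^{l+2}}))^p\big)~.
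\]
Since $S_p(\alpha)=\infty$, this contradicts $E_I\le1$ for large $I$.
\end{proof}

\section{Prioritized Dimension Reduction}\label{sec:jl}

All norms in this section are Euclidean. We begin with the extension theorem, and then use it to reduce the dimension.

\subsection{Extension of Near-Isometries}

After scaling, any map of distortion $1+\eta$ satisfies the hypothesis of the next theorem. The order of $Q-1$ is optimal by \cite{MMMR18}.

\begin{theorem}\label{thm:ext}
Let $0<\eta\le1/2$ and $A\subseteq\R^d$, and let $f:A\to\R^m$ be injective, with $f$ and $f^{-1}$ both $\sqrt{1+\eta}$-Lipschitz. Then there is a map $F:\R^d\to\R^m\oplus\R^{2d+m}$ such that $F(a)=(f(a),0)$ for $a\in A$, and for all $x,y\in\R^d$,
\[
Q^{-1}\|x-y\|^2\le\|F(x)-F(y)\|^2\le Q\|x-y\|^2~,\qquad\text{where }Q=\cosh\frac{\pi^2}{2\ln(1/\eta)}~.
\]
In particular, $F$ has distortion at most $Q=1+O(1/\log^2(1/\eta))$.
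\end{theorem}

\paragraph{Proof overview.}
To each $x\in\R^d$ we attach an analytic function $c_x$ on the unit disc, with $c_x(0)=(x,0)$. On the unit circle, its imaginary part is a fixed contraction of its real part. For any two points, this makes the real part of the sum of the squared coordinates of $c_x-c_y$ a nonnegative harmonic function. Such a function is almost constant near $0$. The contraction is chosen so that, for $a\in A$, the curve $c_a$ rotates $(a,0)$ into $(0,f(a))$ within a short distance of $0$.

\begin{proof}
Let $W=\R^d\oplus\R^m$, and let $L_2$ be the space of square-integrable functions from $(0,\pi)$ to $W$, with the measure $d\theta/\pi$. To a power series $c(z)=\sum_{n\ge0}\hat c_nz^n$ with square-summable coefficients $\hat c_n\in W$, associate
\[
e(\theta)=\sum_{n\ge0}\hat c_n\cos n\theta\qquad\text{and}\qquad s(\theta)=\sum_{n\ge1}\hat c_n\sin n\theta
\]
in $L_2$. These are the real and imaginary parts of the boundary value $c(e^{\ii\theta})$. The sines form an orthogonal basis, so the linear map $\mathcal H:L_2\to L_2$ that sends $s$ to $e-\hat c_0$ is well defined and preserves norms. For real $r\in(-1,1)$,
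\begin{equation}\label{eq:poisson}
\|c(r)\|^2=\frac1\pi\int_0^\pi P_r(\theta)\big(\|e(\theta)\|^2-\|s(\theta)\|^2\big)\,d\theta~,\qquad P_r(\theta)=\frac{1-r^2}{1-2r\cos\theta+r^2}~.
\end{equation}
When $c$ is a polynomial, this is the Poisson formula for the real part of the sum of the squares of its coordinates. The general case follows by approximation in $L_2$.

\paragraph{The curves of $A$.}
Let $v=\frac12\ln(1/\eta)$ and $\zeta(z)=\frac{4v}\pi\artanh z$. The function $\zeta$ maps the disc into the strip $|{\rm Im}\,\zeta|<v$. For $0<\theta<\pi$ we have $\zeta(e^{\ii\theta})=u+\ii v$, where $u=u(\theta)=\frac{2v}\pi\ln\cot\frac\theta2$. For $a\in A$ define
\[
c_a(z)=\big(\cos\zeta(z)\cdot a,\ \sin\zeta(z)\cdot f(a)\big)~.
\]
This is a bounded analytic function with real coefficients, and $c_a(0)=(a,0)$. Its boundary parts are
\[
e_a=\cosh v\cdot\big(\cos u\cdot a,\ \sin u\cdot f(a)\big)~,\qquad s_a=\sinh v\cdot\big(-\sin u\cdot a,\ \cos u\cdot f(a)\big)~.
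\]
Let $\tilde f:\R^d\to\R^m$ and $\tilde g:\R^m\to\R^d$ be Kirszbraun extensions of $f$ and $f^{-1}$. For all $\theta$ outside the countable set where $\sin u\cos u=0$, define $R_\theta:W\to W$ by
\[
R_\theta(x,y)=\sinh v\cdot\bigg(-\sin u\cdot\tilde g\Big(\frac y{\cosh v\sin u}\Big),\ \cos u\cdot\tilde f\Big(\frac x{\cosh v\cos u}\Big)\bigg)~.
\]
Then $R_\theta(e_a(\theta))=s_a(\theta)$, and $R_\theta$ is Lipschitz with constant
\[
\kappa=\sqrt{1+\eta}\cdot\tanh v=\frac{1-\eta}{\sqrt{1+\eta}}<1~.
\]
Moreover, $R_\theta$ depends continuously on $\theta$ where it is defined, and $R_\theta(0)$ is bounded. Hence $(Re)(\theta)=R_\theta(e(\theta))$ defines a $\kappa$-Lipschitz map $R:L_2\to L_2$.

\paragraph{The other curves.}
For $x\in\R^d$, the contraction $e\mapsto(x,0)+\mathcal H(Re)$ of $L_2$ has a unique fixed point $e_x$. Put $s_x=Re_x$. Let $c_x$ be the power series with constant term $(x,0)$ whose other coefficients are the sine coefficients of $s_x$. Its boundary parts are $e_x$ and $s_x$. For $x\in A$, uniqueness shows that $c_x$ is the curve defined above.

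Fix $x,y\in\R^d$. Since $R_\theta$ is a contraction,
\[
D(\theta):=\|e_x(\theta)-e_y(\theta)\|^2-\|s_x(\theta)-s_y(\theta)\|^2\ge0
\]
almost everywhere. By \eqref{eq:poisson} applied to $c_x-c_y$ at $0$, the average of $D$ is $\|x-y\|^2$.

Now take $r=\tanh(\pi^2/(8v))$, so that $\zeta(\pm r)=\pm\pi/2$ and $(1+r^2)/(1-r^2)=\cosh(\pi^2/(4v))=Q$. Define
\[
F(x)=\frac{c_x(r)-c_x(-r)}2\oplus\frac{c_x(r)+c_x(-r)}2~.
\]
For $a\in A$ we have $c_a(\pm r)=(0,\pm f(a))$, so $F(a)=(f(a),0)$ after reordering the coordinates. By the parallelogram law and \eqref{eq:poisson},
\[
\|F(x)-F(y)\|^2=\frac1\pi\int_0^\pi\frac{P_r(\theta)+P_{-r}(\theta)}2\,D(\theta)\,d\theta~.
\]
The theorem follows, because $D\ge0$ and
\[
\frac{P_r(\theta)+P_{-r}(\theta)}2=\frac{1-r^4}{(1+r^2)^2-4r^2\cos^2\theta}\in[1/Q,\,Q]~.\qedhere
\]
\end{proof}

\subsection{Upper Bound}

\begin{theorem}\label{thm:jl}
For $0<\eps\le1$, every finite $X\subset\R^d$, with any priority ranking, embeds into $\ell_2$ with distortion $1+\eps$ and prioritized dimension $\min\{j,\,2^{O(1/\sqrt\eps)}\log j\}$.
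\end{theorem}

Let $K(\tau)=\{x_j:\log j\le2^\tau\}$ for $\tau\ge0$, and $K(\tau)=\emptyset$ for $\tau<0$. We say that one map {\em replaces another with error $\delta$} if, for every pair of points, their squared distances under the two maps agree up to a factor of $e^{\pm\delta}$. Errors add up under successive replacements. However, if each summand of a direct sum is replaced with error $\delta$, then the whole sum is replaced with error only $\delta$. The proof exploits this difference, using the following splitting step.

\begin{lemma}\label{lem:split}
Let $h:X\to\R^D$, $\tau\ge0$ and $b\ge1$. There are maps $h':X\to\R^m$ and $h'':X\to\R^{2D+m}$, with $m=O(2^{\tau+2b})$, such that $h'\oplus h''$ replaces $h$ with error $O(1/b^2)$. Both maps vanish wherever $h$ does, and $h''$ also vanishes on $K(\tau)$.
\end{lemma}
\begin{proof}
Let $A=h(K(\tau))\cup\{0\}$ and $\eta=2^{-b}$. Let $f$ be a suitably scaled linear Johnson--Lindenstrauss map of distortion $1+\eta$ on $A$. Let $F$ extend $f|_A$ as in Theorem~\ref{thm:ext}, and write $F\circ h=h'\oplus h''$. Then $\ln Q=O(1/b^2)$, and the vanishing properties follow from $F(a)=(f(a),0)$ and $f(0)=0$.
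\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jl}]
Call a finite direct sum $F=\bigoplus_{i\ge0}F_i$ of maps on $X$ {\em $w$-graded} if each $F_i$ vanishes on $K((i-1)w)$ and has at most $2^{(i+2)w}$ coordinates. We claim that if $w$ exceeds an absolute constant, then every $2w$-graded map can be replaced by a $w$-graded map with error $O(1/w^2)$.

Consider a summand $F_i$ of a $2w$-graded map. It vanishes on $K((2i-2)w)$ and has at most $2^{(2i+4)w}$ coordinates. Start from $h=F_i$. For $q=2i-1,\,2i,\,2i+1,\,2i+2$ in turn (omitting $q=-1$), apply Lemma~\ref{lem:split} with $\tau=qw$ and $b=w/2$. Set aside $h'$ as a piece with label $q$, and continue with $h=h''$. The map that remains at the end is a piece with label $2i+3$.

Every piece with label $q$ vanishes on $K((q-1)w)$ and has $O(2^{(q+1)w})$ coordinates. For the last piece, this is because each of the four splits only doubles the number of coordinates and adds $O(2^{(2i+3)w})$ new ones. Do this for all $i$, and concatenate the pieces that have the same label. There are at most three of them for each label $q$, so for large $w$ they have at most $2^{(q+2)w}$ coordinates in total. Each $F_i$ was replaced with error $O(1/w^2)$, and the claim follows.

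Let $w_0=C/\sqrt\eps$ for a large constant $C$. The identity map, viewed as a single summand $F_0$, is $2^Nw_0$-graded for large $N$. Applying the claim $N$ times gives a $w_0$-graded map $F$, with total error
\[
\sum_{k\ge0}O\big((2^kw_0)^{-2}\big)=O(\eps/C^2)~.
\]
So $F$ has distortion at most $1+\eps$. Given $j$, let $i\ge0$ be minimal with $x_j\in K(iw_0)$. Then $F_{i'}(x_j)=0$ for all $i'>i$. Hence $F(x_j)$ is supported on the first $O(2^{(i+2)w_0})=O(2^{3w_0}\log j)$ coordinates. Finally, pass to the Gram--Schmidt basis of $F(x_1),F(x_2),\dots$. This does not increase the bound, and $x_j$ now uses at most $j$ coordinates.
\end{proof}

\subsection{Lower Bound}

Theorem~\ref{thm:jl} is tight up to the constant in the exponent, already for subsets of $\{0,\pm1\}^N$. The reason is that a near-isometry is almost additive, so it cannot move sums of high priority vectors far from the span of their images.

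\begin{theorem}\label{thm:jl-low}
There are absolute constants $c,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Suppose that every finite Euclidean set, with any priority ranking, embeds into $\ell_2$ with distortion $1+\eps$ and prioritized dimension $\beta$. Then $\beta(j)=\Omega(\min\{j,\,2^{c/\sqrt\eps}\log j\})$ for all $j\ge2$.
\end{theorem}
\begin{proof}
Let $k=2^q$ with $(q+1)\sqrt\eps\le1/50$, let $s\ge1$ be an integer, and let $N=ks$. We first show that
\begin{equation}\label{eq:low}
\beta(k2^s+1)=\Omega(ks)~.
\end{equation}
Let $X=\{0,\pm1\}^N$, and divide the coordinates into $k$ blocks of size $s$. Rank $0$ first, and next the $k2^s$ vectors whose support is exactly one block. The embedding $F$ maps these points into $\R^m$, where $m=\beta(k2^s+1)\ge1$. After scaling and translating, $F(0)=0$ and
\[
\|x-y\|^2\le\|F(x)-F(y)\|^2\le(1+3\eps)\|x-y\|^2~.
\]
In any quadrilateral $p_1p_2p_3p_4$, the sum of the squared sides exceeds the sum of the squared diagonals by $\|p_1-p_2+p_3-p_4\|^2$. For $x,y\in X$ with disjoint supports, apply this to the images of $0,x,x+y,y$. Together with the parallelogram law for $F(x)$ and $F(-x)$, we get
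\begin{equation}\label{eq:additive}
\|F(x+y)-F(x)-F(y)\|^2\le6\eps\|x+y\|^2~,\qquad\|F(x)+F(-x)\|^2\le12\eps\|x\|^2~.
\end{equation}

Let $P$ be the projection onto the orthogonal complement of $\R^m$, and let $\varphi(x)=P(F(x)-F(-x))/2$. We claim that if $\sigma$ is a uniform sign vector on a fixed union of $2^i$ blocks, then
\[
(\E\|\varphi(\sigma)\|^2)^{1/2}\le i\sqrt{6\eps\cdot2^is}~.
\]
For $i=0$ we have $\varphi(\sigma)=0$. For $i\ge1$, split $\sigma$ into two independent halves $\sigma',\sigma''$. Since $\varphi$ is odd, $\varphi(\sigma')$ and $\varphi(\sigma'')$ have mean zero. So by induction $\E\|\varphi(\sigma')+\varphi(\sigma'')\|^2\le(i-1)^2\cdot6\eps\cdot2^is$. By \eqref{eq:additive}, $\varphi(\sigma)$ is within $\sqrt{6\eps\cdot2^is}$ of $\varphi(\sigma')+\varphi(\sigma'')$, and the claim follows.

Take $i=q$ and use the second inequality in \eqref{eq:additive}. For uniform $\sigma\in\{\pm1\}^N$ this gives $\E\|PF(\sigma)\|^2\le6\eps(q+1)^2N\le N/400$. Hence at least half of the sign vectors are mapped to within $\sqrt N/10$ of $\R^m$. A Hamming ball of radius $N/4$ has at most $2^{0.82N}$ points. So among these vectors we can greedily choose at least $2^{0.18N-1}$ at pairwise Euclidean distance at least $\sqrt N$. The projections of their images onto $\R^m$ are $0.8\sqrt N$-separated and have norm at most $2\sqrt N$. Comparing volumes gives $6^m\ge2^{0.18N-1}$, which proves \eqref{eq:low}.

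Let $k_0=2^{\Theta(1/\sqrt\eps)}$ be the largest admissible $k$. If $j>4k_0^2$, apply \eqref{eq:low} with $k=k_0$ and $s=\lfloor\log((j-1)/k_0)\rfloor$ to get $\beta(j)=\Omega(k_0\log j)$. If $3\le j\le4k_0^2$, apply it with $s=1$ and the largest admissible $k\le(j-1)/2$. This gives $\beta(j)=\Omega(\min\{j,k_0\})$, which is $\Omega(\min\{j,\sqrt{k_0}\log j\})$ in this range. Finally, $\beta(2)\ge1$ because $F$ is injective.
\end{proof}

\end{document}
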